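\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\R{\mathbb{R}}
\def\bbP{\mathbb{P}}
\def\bbE{\mathbb{E}}
\def\Bb{\mathcal{B}}
\def\Hh{\mathcal{H}}
\def\Ll{\mathcal{L}}
\def\Tt{\mathcal{T}}
\def\eps{\varepsilon}
\def\dd{\,{\rm d}}
\def\val{{\rm val}}

\begin{document}

\title[Newton systems in linear programming]{Linear programming needs polynomially many Newton systems: a lower bound for randomized black-box algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Interior point methods reduce a linear program of size $n$ to about $\sqrt n$ linear systems that differ only by their diagonal. We show that this number cannot be made polylogarithmic by any algorithm that accesses the constraint matrix only through such systems and through matrix-vector products. The algorithm may be randomized, may choose arbitrary positive diagonals, and has unlimited computing power. Up to logarithmic factors, it needs $n^{1/6}$ requests to estimate the optimal value of a normalized program within $1/100$, and $n^{1/3}$ requests to compute it exactly. If each system may be solved for many right-hand sides at once, then polylogarithmically many rounds are possible only with a nearly linear number of right-hand sides.
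\end{abstract}

\maketitle

{\small {\bf Keywords.} Linear programming, Newton's method, interior point methods, oracle complexity, randomized algorithms

\vspace{5pt}

{\bf AMS subject classification.} 90C05, 90C51, 90C60, 68Q17}

\section{Introduction}

\subsection{Motivations and presentation of the problem}

Consider a linear program and its dual,
\begin{equation}\label{eq:LP}
\min\{c^\top x \;:\; Ax\ge b,\ x\ge0\},\qquad \max\{b^\top y\;:\;A^\top y\le c,\ y\ge 0\},
\end{equation}
with $A\in\R^{n_1\times n_2}$. We call $n_1+n_2$ its \emph{size} and denote by $\val$ its optimal value. A pair $w=(x,y)$ is optimal if and only if
\begin{equation}\label{eq:LCP}
w\ge0,\qquad Sw+q\ge0,\qquad \langle w,Sw+q\rangle=0,
\end{equation}
where
\begin{equation}\label{eq:S}
S=\begin{pmatrix}0&-A^\top\\ A&0\end{pmatrix},\qquad q=\begin{pmatrix}c\\-b\end{pmatrix}.
\end{equation}
The only nonlinearity in~\eqref{eq:LCP} is the complementarity graph. One may replace it, coordinate by coordinate, by a smooth curve $\tau\mapsto(\phi(\tau),\psi(\tau))$ with $\phi'>0>\psi'$, and apply Newton's method to $\psi(\tau)=S\phi(\tau)+q$. Whatever the curve and its parametrization, each step is a system
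\begin{equation}\label{eq:Newton}
(D+S)\zeta=r,\qquad D \text{ diagonal with positive entries},
\end{equation}
with $D={\rm diag}(-\psi'/\phi')$. The steps of interior point methods have the same form, and so do the normal equations of the standard-form matrix $(A\;\;{-I})$ with positive weights. We call~\eqref{eq:Newton} a \emph{Newton system}. It is uniquely solvable because $S$ is skew-symmetric.

For a program of size $n$, path-following methods reach accuracy $\eps$ with $O(\sqrt n\log(n/\eps))$ Newton systems~\cite{Ren88,YTM94}. Lee and Sidford~\cite{LS14} replaced $n$ by the rank, up to logarithmic factors. Their method is randomized: it estimates leverage scores by solving Newton systems with random right-hand sides. Exponents below $1/2$ are known for structured problems, see for instance~\cite{Mad13}, and the iteration counts observed in practice grow about logarithmically~\cite{Gon12}. This raises the question of whether some choice of diagonals and right-hand sides solves every linear program with polylogarithmically many systems. It is the black-box form of the question whether linear programs are inherently harder than linear systems, which is stated in~\cite[Question~1.5]{VWW20} and studied there in communication models.

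The classical lower bounds concern particular families of methods. They cover certain long-step primal-dual algorithms~\cite{TY96} and methods that follow a central path~\cite{DNT08,ABGJ18,AGV22}. They say nothing about an algorithm that chooses its systems differently. The P-completeness of linear programming~\cite{DLR79} gives only conditional evidence, and only when the work between two systems is itself highly parallel.

Bounds valid for arbitrary algorithms are known when the matrix is accessed through matrix-vector products. See~\cite{SER18,BHSW20,DEM26} for eigenvalue problems and linear systems, and~\cite{KS24,WF26} for matrix games. These are the closest results to ours. In that model a single linear system is already hard, whereas here it costs one request. We know of no earlier polynomial lower bound for randomized linear programming algorithms that may solve arbitrary Newton systems.

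\subsection{The oracle model and the main result}

\begin{Def}[$(R,T)$-algorithm]\label{Def:algo}
An \emph{$(R,T)$-algorithm} is given $b$ and $c$, but not $A$, and proceeds in at most $R$ rounds. In each round it chooses one positive diagonal matrix $D$ and a finite list of \emph{requests}. A request specifies a vector $r$ and asks either for $(D+S)^{-1}r$ or for $Sr$. The answers are exact. There are at most $T$ requests in total, after which the algorithm returns a real number. All its choices are Borel functions of the answers from the previous rounds and of a random seed.
\end{Def}

There is no restriction on the conditioning of $D$, on the memory, or on the work done between two rounds. One may think of $R$ as the number of factorizations and of $T$ as the number of back-substitutions and products. An algorithm that makes $T$ requests in any adaptive manner is a $(T,T)$-algorithm.

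\begin{Def}[normalized programs]
The class $\Ll_n$ consists of the programs~\eqref{eq:LP} of size at most $n$ whose data $A,b,c$ have entries in $[-1,1]$ and which have an optimal pair with entries in $[0,1]$. An algorithm has \emph{accuracy $\eps$ on $\Ll_n$} if, for every program of $\Ll_n$, its output is within $\eps$ of $\val$ with probability at least $2/3$.
\end{Def}

A lower bound for estimating the value is also a lower bound for finding a solution. Indeed, if $x\ge0$ violates no constraint by more than $\eps/n$ and $c^\top x\le\val+\eps$, then testing with the dual solution gives $|c^\top x-\val|\le\eps$.

\begin{thm}\label{thm:main}
There is a universal constant $C_1$ with the following property. Let $n\ge2$, $R,T\ge1$ and $0<\eps\le1/100$. If an $(R,T)$-algorithm has accuracy $\eps$ on $\Ll_n$, then
\begin{equation}\label{eq:main}
n\le C_1R^2\theta^2\left(T+\theta^2\log n\right)\log n,
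\qquad\text{where}\quad \theta=1+\frac{R}{\log(1/\eps)}.
\end{equation}
\end{thm}

\begin{coro}\label{coro:main}
There is a universal constant $C_2>0$ such that, under the assumptions of Theorem~\ref{thm:main}:
\begin{enumerate}[(i)]
\item $T\ge C_2\,n^{1/6}(\log n)^{-1/3}$;
\item if $T\le n^{1-\alpha}$ with $0<\alpha\le2/3$, then $R\ge C_2\,n^{\alpha/4}(\log n)^{-1/3}$;
\item if $R\le(\log n)^{O(1)}$, then $T\ge n/(\log n)^{O(1)}$ for large $n$;
\item if $\eps\le\exp(-n^{1/3})$, and in particular if the value is computed exactly, then $T\ge C_2(n/\log n)^{1/3}$.
\end{enumerate}
\end{coro}

Item (i) answers the black-box question in the negative. Item (iii) is optimal up to logarithmic factors, since one round of $n$ products reveals $A$. The exponent in (i) does not match the upper bound $1/2$, and we do not determine the optimal exponent.

The proof hides a path of large entries in a layered Gaussian matrix. The optimal value depends on the length of the path, and we show that each round uncovers at most one more edge. Chains uncovered one link at a time go back to Nemirovski and Yudin~\cite{NY83}, and were used against randomized algorithms in~\cite{WS16}. There the chain is hidden by a rotation, which would destroy the complementarity structure. Hiding a signal in Gaussian noise against adaptive products is the approach of~\cite{SER18}.

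The main difficulty is that a Gaussian matrix is no longer Gaussian once the solution of a Newton system is known. Its density is multiplied by a determinant, as in the Kac--Rice formula~\cite{AW09}. We observe that this determinant is a nonnegative quadratic polynomial along any one column direction, hence a sum of squares of affine functions. Conditionally on an auxiliary variable, the column is therefore still Gaussian outside a subspace of dimension $2T$, whatever the diagonals were.

\subsection{Outline of the paper}

The hard programs are built in~\S\ref{sec:programs}. We compute their value in~\S\ref{ssec:value} and simplify their Newton systems in~\S\ref{ssec:reduction}. The information carried by these systems is studied in~\S\ref{sec:info}. After two technical lemmas in~\S\ref{ssec:technical}, we describe the conditional law of one column in~\S\ref{ssec:column} and bound the progress along the path in~\S\ref{ssec:progress}. Theorem~\ref{thm:main} and Corollary~\ref{coro:main} are proved in~\S\ref{sec:proof}.

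\section{A family of layered linear programs}\label{sec:programs}

\subsection{Construction of the programs}

Fix integers $k,L\ge1$ and real numbers $h\ge1$ and $\nu\ge2$, and set
$$
N=(L+1)k,\qquad \kappa=6h\nu,\qquad \omega_l=(1-1/\nu)^l\quad(l\ge0).
$$
A vector $z\in\R^N$ is split into \emph{layers} $z^0,\dots,z^L\in\R^k$. The canonical basis of $\R^k$ is $(e_j)$. We equip $\Bb=(\R^{k\times k})^L$ with its usual Euclidean structure. For $B=(B_1,\dots,B_L)\in\Bb$, define the $N\times N$ matrix $M(B)$ by
\begin{equation}\label{eq:M}
(M(B)z)^l=B_{l+1}^\top z^{l+1}-B_lz^{l-1},\qquad 0\le l\le L,
\end{equation}
where terms with an index out of range are omitted. This matrix is skew-symmetric and linear in $B$.

\begin{Def}[planted path of length $m$]\label{Def:Pm}
Let $0\le m\le L$ and $i_0=1$. Draw independently matrices $G_1,\dots,G_L$ with independent standard Gaussian entries, uniform indices $i_1,\dots,i_m\in\{1,\dots,k\}$, and uniform signs $\sigma_1,\dots,\sigma_m$. Set $\Pi_m=(i_l,\sigma_l)_{1\le l\le m}$ and
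$$
B_l=\begin{cases}G_l+\kappa\sigma_l\,e_{i_l}e_{i_{l-1}}^\top&\text{if } l\le m,\\ G_l&\text{if } l>m.\end{cases}
$$
The law of $(\Pi_m,B)$ is denoted by $\bbP_m$ and the expectation by $\bbE_m$. A sample is \emph{regular} if all the entries of $G_1,\dots,G_L$ lie in $[-h,h]$.
\end{Def}

Let $E\in\R^{2N\times N}$ be given by $Ez=(z,-z)$. Let $\omega\in\R^{2N}$ be equal to $\omega_l$ on both copies of layer $l$. Let $e_\star\in\R^N$ be equal to $e_1$ on layer $0$ and to zero elsewhere. We set
\begin{equation}\label{eq:SB}
S=\begin{pmatrix}\frac1{2\kappa}EM(B)E^\top&I\\-I&0\end{pmatrix},\qquad
q=\begin{pmatrix}\frac1{4\nu}\omega-\frac12Ee_\star\\ \omega\end{pmatrix}.
\end{equation}
In $\R^{2N}\times\R^{2N}$, call \emph{primal} the coordinates of the even layers of the first factor and of the odd layers of the second factor. Call the others \emph{dual}. The skew-symmetric matrix $S$ only couples primal coordinates with dual ones. After reordering, \eqref{eq:SB} therefore has the form~\eqref{eq:S}. It defines a linear program ${\rm LP}(B)$ of size $4N$, whose vectors $b$ and $c$ do not depend on $B$.

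\subsection{The optimal value}\label{ssec:value}

Given $\Pi_m$, set $\bar\sigma_l=\sigma_1\cdots\sigma_l$, with $\bar\sigma_0=1$, and define $z\in\R^N$ by
$$
z^l=\bar\sigma_l\,\omega_l\,e_{i_l}\quad (l\le m),\qquad z^l=0\quad(l>m).
$$
Set $\gamma_0=\frac12$, $\gamma_l=\frac1{2\kappa}\langle z^l,B_lz^{l-1}\rangle$ for $1\le l\le m$, and
\begin{equation}\label{eq:vm}
v_m=\sum_{l=0}^m(-1)^l\Big(\frac{\omega_l^2}{4\nu}-\gamma_l\Big).
\end{equation}
Note that $v_m$ is a function of $\Pi_m$ and $B_1,\dots,B_m$ only.

\begin{lem}\label{lem:value}
For a regular sample of $\bbP_m$, the program ${\rm LP}(B)$ belongs to $\Ll_{4N}$ and its value is $v_m$. If $m\ge1$, then moreover $|v_m-v_{m-1}|\ge\omega_m^2/3$.
\end{lem}

\begin{proof}
The entries of $B$ are bounded by $\kappa+h\le2\kappa$, so those of $S$ and $q$ lie in $[-1,1]$. Let $f=\frac12e_\star-\frac1{2\kappa}M(B)z$, and put $\omega_{-1}=1$. The contribution of the matrices $G_l$ and $G_{l+1}$ to any entry of $f^l$ is bounded in absolute value by
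$$
\frac{h(\omega_{l-1}+\omega_{l+1})}{2\kappa}\le\frac{3h\omega_l}{2\kappa}=\frac{\omega_l}{4\nu}.
$$
The rest of $f^l$ vanishes if $l>m$. If $l\le m$, it equals $\frac12\bar\sigma_l(\omega_{l-1}-\omega_{l+1}{\bf 1}_{l<m})e_{i_l}$. Since $\omega_{l-1}-\omega_{l+1}\ge\omega_l/\nu$, we obtain
\begin{equation}\label{eq:force}
\frac{\omega_l}{4\nu}\le\bar\sigma_lf^l_{i_l}\le1\quad\text{for } l\le m,\qquad
|f^l_j|\le\frac{\omega_l}{4\nu}\quad\text{for all other entries}.
\end{equation}

Define $w=\big((Ez)^+,(Ef-\frac{\omega}{4\nu})^+\big)$, with positive parts taken entrywise. Its entries lie in $[0,1]$. As $E^\top(Ez)^+=z$, one has
$$
Sw+q=\Big(\big(\tfrac{\omega}{4\nu}-Ef\big)^+,\ \omega-(Ez)^+\Big)\ge0.
$$
On the support of $(Ez)^+$, we have $(Ez)^+=\omega$, and $Ef\ge\frac\omega{4\nu}$ by~\eqref{eq:force}. Off this support, $Ef\le\frac\omega{4\nu}$. Hence $w$ solves~\eqref{eq:LCP}.

The value is the sum of $q_iw_i$ over the primal coordinates, that is,
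$$
\val=-\frac12+\sum_{l\le m,\ l\text{ even}}\frac{\omega_l^2}{4\nu}+\sum_{l\le m,\ l\text{ odd}}\Big(\langle z^l,f^l\rangle-\frac{\omega_l^2}{4\nu}\Big).
$$
By~\eqref{eq:M}, $\langle z^l,f^l\rangle$ equals $\gamma_l-\gamma_{l+1}$ for $l<m$ and $\gamma_m$ for $l=m$. This gives $\val=v_m$. Finally, for $m\ge1$,
$$
\gamma_m-\frac{\omega_m^2}{4\nu}\ge\Big(\frac{\kappa-h}{2\kappa}-\frac1{4\nu}\Big)\omega_m^2=\Big(\frac12-\frac1{3\nu}\Big)\omega_m^2\ge\frac{\omega_m^2}3,
$$
which proves the last assertion.
\end{proof}

\subsection{Reduction of the Newton systems}\label{ssec:reduction}

\begin{lem}\label{lem:reduction}
On the programs ${\rm LP}(B)$, every $(R,T)$-algorithm can be simulated by an $(R,T)$-algorithm whose requests concern $M(B)$ instead of $S$.
\end{lem}

\begin{proof}
Write $M=M(B)$. A product by $S$ requires one product by $M$. Consider next the system
$$
\big({\rm diag}(D_1,D_2)+S\big)(\zeta_1,\zeta_2)=(r_1,r_2).
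$$
Its second block gives $\zeta_2=D_2^{-1}(r_2+\zeta_1)$. With $D_3=(D_1+D_2^{-1})^{-1}$ and $r_3=r_1-D_2^{-1}r_2$, the first block becomes
\begin{equation}\label{eq:elim}
\zeta_1=D_3\Big(r_3-\frac1{2\kappa}EM\zeta\Big),\qquad\text{where }\zeta=E^\top\zeta_1.
\end{equation}
The matrix $D=2\kappa(E^\top D_3E)^{-1}$ is positive, diagonal, and independent of $(r_1,r_2)$. Applying $DE^\top$ to~\eqref{eq:elim} yields $(D+M)\zeta=DE^\top D_3r_3$. One request thus provides $\zeta$, and then $M\zeta$ by subtraction. The vectors $\zeta_1$ and $\zeta_2$ follow.
\end{proof}

\section{About the information carried by Newton systems}\label{sec:info}

In this section we fix a deterministic $(R,T)$-algorithm whose requests concern $M(B)$, and we take $L=R+1$. Rounds without requests are allowed, so we may assume that there are exactly $R$ rounds.

Each request produces a pair $(z,M(B)z)$. For a product, $z$ is the requested vector. For a system, $z$ is the solution and $M(B)z=r-Dz$. The \emph{transcript} $\Tt_m$ is the list of the pairs produced during the first $m$ rounds. We set
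$$
Y^l_m={\rm span}\{z^l\;:\;(z,M(B)z)\in\Tt_m\}\subset\R^k,\qquad \dim Y_m^l\le T.
$$
For a subspace $V\subset\R^k$, we denote by $P_V$ the orthogonal projection onto $V$ and write
\begin{equation}\label{eq:leverage}
\lambda(V,j)=|P_Ve_j|^2,\qquad\text{so that}\quad\sum_{j=1}^k\lambda(V,j)=\dim V.
\end{equation}

\subsection{Two technical lemmas}\label{ssec:technical}

The first lemma describes the effect of one Newton system on the law of $B$.

\begin{lem}\label{lem:coarea}
Let $B$ have a density $\varphi$ with respect to the Lebesgue measure of an affine subspace $\Phi\subset\Bb$. Fix a positive diagonal matrix $D$ and $r\in\R^N$, and let $\zeta(B)=(D+M(B))^{-1}r$. For almost every value $z$ of $\zeta(B)$, the law of $B$ given $\zeta(B)=z$ has a density proportional to $\varphi Q$ on the affine space
$$
\Phi_z=\{B\in\Phi\;:\;(D+M(B))z=r\}.
$$
The function $Q$ is positive on $\Phi_z$ and has the form
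\begin{equation}\label{eq:Q}
Q(B)=\det\big(U_z^\top(D+M(B))V_z\big),
\end{equation}
where the matrices $U_z,V_z$ do not depend on $B\in\Phi_z$. An empty determinant equals~$1$.
\end{lem}

\begin{proof}
Write $J(B)=D+M(B)$, and let $\Phi_0$ be the direction of $\Phi$. For $z\in\R^N$, define the linear map $\Gamma_z:\Phi_0\to\R^N$ by $\Gamma_zZ=M(Z)z$. The map $\zeta$ is real analytic on $\Phi$, its fibers are the spaces $\Phi_z$, and
\begin{equation}\label{eq:dzeta}
{\rm d}\zeta_B=-J(B)^{-1}\Gamma_{\zeta(B)}.
\end{equation}
Let $\rho$ be the maximal rank of ${\rm d}\zeta$. If $\rho=0$, then $\zeta$ is constant and there is nothing to prove. Otherwise, let $\Omega$ be the set where the rank equals $\rho$. It is open, it has full measure by analyticity, and it is a union of fibers by~\eqref{eq:dzeta}.

By the constant rank theorem, each point of $\Omega$ has a neighborhood on which $\zeta$ is a submersion onto a $\rho$-dimensional submanifold of $\R^N$. Let ${\rm Jac}(B)$ be the product of the nonzero singular values of ${\rm d}\zeta_B$. Partition $\Omega$ into countably many Borel subsets of such neighborhoods, and apply the coarea formula for submersions (see~\cite[3.2.22]{Fed69}) to each of them. For every Borel function $\psi\ge0$, this gives
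\begin{equation}\label{eq:coarea}
\int_\Omega\psi\varphi\dd B=\int_{\zeta(\Omega)}\Big(\int_{\Phi_z}\frac{\psi\varphi}{\rm Jac}\dd B\Big)\dd{\sf H}^\rho(z),
\end{equation}
where ${\sf H}^\rho$ is the Hausdorff measure, which is $\sigma$-finite on $\zeta(\Omega)$. The conditional density on $\Phi_z$ is thus proportional to $\varphi/{\rm Jac}$.

Fix $z\in\zeta(\Omega)$. For $B\in\Phi_z$, the range of ${\rm d}\zeta_B$ is the tangent space at $z$ of one of the above submanifolds. This range is therefore locally constant on $\Phi_z$, hence constant since $\Phi_z$ is connected. Let the columns of $V_z$ be an orthonormal basis of this range, and let those of $U_z$ be an orthonormal basis of the range of $\Gamma_z$. By~\eqref{eq:dzeta}, $J(B)$ maps the first space bijectively onto the second. So the function~\eqref{eq:Q} does not vanish on $\Phi_z$, and ${\rm Jac}(B)\,|Q(B)|$ is the product of the nonzero singular values of $\Gamma_z$. This product depends only on $z$. Finally, $Q$ has constant sign on $\Phi_z$, and changing the sign of one column of $U_z$ if necessary makes it positive.
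\end{proof}

The second lemma says that a fixed linear map cannot concentrate a Gaussian vector on the position of a spike, except for a few positions.

\begin{lem}\label{lem:deloc}
Let $W\subset\R^k$ be a subspace, let $K\in\R^{k\times k}$, and let $\xi$ be a standard Gaussian vector of $\R^k$. There are numbers $a_j\ge0$ with
$$
\sum_{j=1}^ka_j\le\dim W+20+8\kappa^2
$$
such that, for all $j$ and all $\beta\in[-\kappa,\kappa]$,
$$
\bbE\,\lambda\big(W+\R K(\xi+\beta e_j),\,j\big)\le a_j.
$$
\end{lem}

\begin{proof}
Replacing $K$ by $P_{W^\perp}K$, we may assume that $v=K(\xi+\beta e_j)$ is orthogonal to $W$. The quantity under the expectation is then $\lambda(W,j)+v_j^2/|v|^2$, with the convention $0/0=0$.

Let $s_1\ge s_2\ge\dots$ be the singular values of $K$, completed by zeros. If $s_6=0$, it suffices to take $a_j=\lambda(W+{\rm range}\,K,j)$. Assume that $s_6>0$, and let $V$ be spanned by the first six left singular vectors. Set
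$$
K'=P_{V^\perp}K,\qquad v'=P_{V^\perp}v,\qquad \Sigma=\sum_i\min(s_i,s_6)^2.
$$
Denote by $\rho_j$ the norm of the $j$-th row of $K'$. Then $\sum_j\rho_j^2\le\Sigma$ and
\begin{equation}\label{eq:split}
\frac{v_j^2}{|v|^2}\le2\lambda(V,j)+2\frac{(v_j')^2}{|v|^2}.
\end{equation}

Each term $t_i=\min(s_i,s_6)^2$ lies in $[0,\Sigma/6]$. By concavity, $\log(1+2tt_i)\ge(6t_i/\Sigma)\log(1+t\Sigma/3)$ for $t\ge0$. Moreover, a Gaussian variable $\chi$ with variance $1$ and any mean satisfies $\bbE e^{-t\chi^2}\le(1+2t)^{-1/2}$. Working in the basis of right singular vectors, we get
$$
\bbE e^{-t|v|^2}\le\prod_i(1+2ts_i^2)^{-1/2}\le(1+t\Sigma/3)^{-3}.
$$
It follows that
$$
\bbE|v|^{-4}=\int_0^\infty t\,\bbE e^{-t|v|^2}\dd t\le\frac9{2\Sigma^2}.
$$
The variable $v_j'$ is Gaussian with second moment at most $(1+\kappa^2)\rho_j^2$, so its fourth moment is at most $3(1+\kappa^2)^2\rho_j^4$. The Cauchy--Schwarz inequality gives $\bbE[(v_j')^2/|v|^2]\le4(1+\kappa^2)\rho_j^2/\Sigma$. In view of~\eqref{eq:split}, we can take
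$$
a_j=\lambda(W,j)+2\lambda(V,j)+8(1+\kappa^2)\rho_j^2/\Sigma.
$$
The bound on the sum follows from~\eqref{eq:leverage}.
\end{proof}

\subsection{The conditional law of one column}\label{ssec:column}

Fix $m\in\{0,\dots,R\}$. We study what remains unknown about column $i_m$ of $B_{m+1}$ after $m$ rounds. Set
$$
\lambda_m=\lambda(Y^m_m,i_m),\qquad p_m=\bbE_m\min(1,\kappa^2\lambda_m).
$$
Let $u$ be the normalized projection of $e_{i_m}$ onto $(Y^m_m)^\perp$, with $u=0$ if $\lambda_m=1$. In both cases $\langle u,e_{i_m}\rangle=\sqrt{1-\lambda_m}$.

For $x\in\R^k$, denote by $[xu^\top]$ the element of $\Bb$ whose block $m+1$ is $xu^\top$ and whose other blocks vanish. Let $\tilde u\in\R^N$ be $u$ placed in layer $m$, and let $\tilde x\in\R^N$ be $x$ placed in layer $m+1$. Then~\eqref{eq:M} gives
\begin{equation}\label{eq:rank2}
M([xu^\top])=\tilde u\tilde x^\top-\tilde x\tilde u^\top.
\end{equation}

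\begin{lem}\label{lem:column}
Under $\bbP_m$, on an enlarged probability space, there are a $\sigma$-algebra $\Hh$, a random subspace $F\subset\R^k$ with $\dim F\le2T$, and a decomposition
$$
B=B^0+[gu^\top],
$$
such that:
\begin{enumerate}[(i)]
\item $\Pi_m$, $\Tt_m$, $F$ and $B^0$ are $\Hh$-measurable;
\item given $\Hh$, the vector $g$ is a standard Gaussian vector of $F^\perp$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $\Pi_m$, the variable $B$ is Gaussian with identity covariance, and its block $m+1$ is centered. Denote its density by $\varphi$. We reveal the answers of the first $m$ rounds one at a time, so that each request is determined by what has already been revealed. A product restricts the current density to an affine subspace. The effect of a system is given by Lemma~\ref{lem:coarea}. Hence, given $(\Pi_m,\Tt_m)$, the variable $B$ has a density proportional to $\varphi Q_1\cdots Q_{T'}$ on the affine space $\Phi$ of the elements of $\Bb$ that agree with all the pairs in $\Tt_m$. Here $T'\le T$, and each $Q_s$ is positive on $\Phi$ and of the form~\eqref{eq:Q}.

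If $u=0$, take $B^0=B$, $F=\{0\}$, and an independent standard Gaussian vector $g$. Assume from now on that $|u|=1$, and set $X=(Y^{m+1}_m)^\perp$. For $x\in X$, the matrix~\eqref{eq:rank2} annihilates the first vector of every pair in $\Tt_m$. Therefore $\Phi$ is invariant under translation by $[xu^\top]$. Write
$$
B=B^*+[xu^\top],\qquad x=P_XB_{m+1}u.
$$
This decomposition is orthogonal. Given $(\Pi_m,\Tt_m,B^*)$, the density of $x$ on $X$ is thus proportional to
\begin{equation}\label{eq:density}
e^{-|x|^2/2}\prod_{s=1}^{T'}Q_s(B^*+[xu^\top]).
\end{equation}

The perturbation~\eqref{eq:rank2} is linear in $x$ and has rank at most $2$. Each factor of the product is therefore a polynomial of degree at most $2$ in $x$. Since it is positive on $X$, it is a finite sum $\sum_\alpha\ell_{s,\alpha}(x)^2$ of squares of affine functions on $X$. These can be chosen measurably, by taking the square root of the matrix of the homogenized quadratic form. Then~\eqref{eq:density} is the sum, over the multi-indices $\boldsymbol\alpha=(\alpha_1,\dots,\alpha_{T'})$, of
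\begin{equation}\label{eq:term}
e^{-|x|^2/2}\prod_{s=1}^{T'}\ell_{s,\alpha_s}(x)^2.
\end{equation}

Draw $\boldsymbol\alpha$, given $(\Pi_m,B)$, with probability proportional to~\eqref{eq:term}. Given $(\Pi_m,\Tt_m,B^*,\boldsymbol\alpha)$, the density of $x$ is then proportional to~\eqref{eq:term}. Let $F$ be spanned by $Y^{m+1}_m$ and by the gradients of the $T'$ functions $\ell_{s,\alpha_s}$. The product in~\eqref{eq:term} depends only on $P_Fx$. Consequently $g=P_{F^\perp}x$ is a standard Gaussian vector of $F^\perp$, independent of $P_Fx$. It remains to set $B^0=B-[gu^\top]$, and to let $\Hh$ be generated by $\Pi_m$, $\Tt_m$, $B^*$, $\boldsymbol\alpha$ and $P_Fx$.
\end{proof}

We now add one edge to the path by a change of measure. Adjoin to the space of Lemma~\ref{lem:column} an independent pair $(j,\sigma)$, uniform in $\{1,\dots,k\}\times\{\pm1\}$, and multiply the probability by
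\begin{equation}\label{eq:LR}
\Lambda=\exp\big(\kappa\sigma(B_{m+1})_{j,i_m}-\kappa^2/2\big).
\end{equation}
Given $(\Pi_m,j,\sigma)$, this shifts one standard Gaussian entry by $\kappa\sigma$. With $(i_{m+1},\sigma_{m+1})=(j,\sigma)$, the pair $(\Pi_{m+1},B)$ now has the law $\bbP_{m+1}$. We keep the notation $\bbP_m$ and $\bbP_{m+1}$ for the two probabilities on the enlarged space.

The next lemma uses only a lower bound on the likelihood ratio, as in Patarin's H-coefficient technique~\cite{Pat08}.

\begin{lem}\label{lem:edge}
Under $\bbP_{m+1}$, the following properties hold.
\begin{enumerate}[(i)]
\item Given $(\Hh,j,\sigma)$, the vector $g$ has the law of $P_{F^\perp}(\xi+\beta e_j)$, where $\xi$ is a standard Gaussian vector of $\R^k$ and $\beta=\kappa\sigma\sqrt{1-\lambda_m}$.
\item Let $Z$ be a random variable with values in $[0,1]$. Let $b_1,\dots,b_k\ge0$ be $\Hh$-measurable and such that $\bbE_{m+1}[Z\,|\,\Hh,j,\sigma]\le b_j$. Then
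$$
\bbE_{m+1}Z\le\bbE_m\Big[\frac1k\sum_{j=1}^kb_j\Big]+p_m+\frac{\kappa^2T}k.
$$
\end{enumerate}
\end{lem}

\begin{proof}
One has $(B_{m+1})_{j,i_m}=\mu_j+\sqrt{1-\lambda_m}\,g_j$, where the numbers $\mu_j=(B^0_{m+1})_{j,i_m}$ are $\Hh$-measurable. So $\Lambda$ depends on $g$ only through the factor $e^{\beta g_j}$, which proves~(i).

Under $\bbP_m$, the conditional variance of $g_j$ is $1-\lambda(F,j)$. Hence
$$
\bbE_m[\Lambda\,|\,\Hh,j,\sigma]=\exp\Big(\kappa\sigma\mu_j-\frac{\kappa^2}2\big[1-(1-\lambda_m)(1-\lambda(F,j))\big]\Big).
$$
Since $\cosh(\kappa\mu_j)\ge1$, the average of this quantity over $\sigma$ is at least $e^{-\kappa^2\lambda_m/2}e^{-\kappa^2\lambda(F,j)/2}$. Therefore
$$
\bbE_{m+1}(1-Z)\ge\bbE_m\Big[\frac1k\sum_{j=1}^k(1-b_j)^+\,e^{-\kappa^2\lambda_m/2}\,e^{-\kappa^2\lambda(F,j)/2}\Big].
$$
The three factors lie in $[0,1]$, so their product is at least
$$
1-b_j-\min(1,\kappa^2\lambda_m)-\kappa^2\lambda(F,j)/2.
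$$
We conclude with $\sum_j\lambda(F,j)\le2T$.
\end{proof}

\subsection{Control of the progress along the path}\label{ssec:progress}

Set
\begin{equation}\label{eq:delta}
\delta=\frac{\kappa^2(2T+21+8\kappa^2)}k.
\end{equation}

\begin{lem}[one round]\label{lem:round}
For $0\le m<R$, one has $p_{m+1}\le p_m+\delta$.
\end{lem}

\begin{proof}
We use the decomposition of Lemma~\ref{lem:column}. The matrix $D$ and the requests of round $m+1$ are determined by $\Tt_m$. They are thus $\Hh$-measurable, and so is the invertible matrix $J_0=D+M(B^0)$. By~\eqref{eq:rank2}, the solution of $(D+M(B))\zeta=r$ satisfies
$$
\zeta=J_0^{-1}r-\langle\tilde g,\zeta\rangle J_0^{-1}\tilde u+\langle\tilde u,\zeta\rangle J_0^{-1}\tilde g.
$$
Let $W$ be spanned by $Y^{m+1}_m$ and by layer $m+1$ of the following vectors: $J_0^{-1}\tilde u$, the vector $J_0^{-1}r$ for each system of round $m+1$, and the vector $r$ for each product of that round. Let $K_0$ be the diagonal block of $J_0^{-1}$ corresponding to layer $m+1$. Then $W$ and $K_0$ are $\Hh$-measurable, $\dim W\le T+1$, and
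$$
Y^{m+1}_{m+1}\subset W+\R K_0g.
$$

Let $(a_j)$ be the numbers constructed in Lemma~\ref{lem:deloc} for $W$ and $K=K_0P_{F^\perp}$. They can be taken $\Hh$-measurable. By Lemma~\ref{lem:edge}(i), the variable $Z=\min(1,\kappa^2\lambda_{m+1})$ satisfies $\bbE_{m+1}[Z\,|\,\Hh,j,\sigma]\le\kappa^2a_j$. Lemma~\ref{lem:edge}(ii) then yields
$$
p_{m+1}=\bbE_{m+1}Z\le\frac{\kappa^2(T+21+8\kappa^2)}k+p_m+\frac{\kappa^2T}k,
$$
and the right-hand side equals $p_m+\delta$.
\end{proof}

The losses of the successive rounds add up, so that the last edge of the path goes unnoticed when $(R+1)\delta$ is small.

\begin{prop}\label{prop:last}
Let $Z$ be a Borel function of $(\Pi_R,B_1,\dots,B_R,\Tt_R)$ with values in $[0,1]$. Then
$$
\bbE_{R+1}Z\le\bbE_RZ+(R+1)\delta.
$$
\end{prop}

\begin{proof}
The transcript $\Tt_0$ is empty, so $p_0=0$. Lemma~\ref{lem:round} gives $p_R\le R\delta$. Now take $m=R$ in~\S\ref{ssec:column}. The first $R$ blocks of $B$ and $B^0$ coincide, so $Z$ is $\Hh$-measurable. We apply Lemma~\ref{lem:edge}(ii) with $b_1=\dots=b_k=Z$ and use $\kappa^2T/k\le\delta$.
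\end{proof}

\section{Proof of the lower bounds}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n<4(R+2)$, then~\eqref{eq:main} holds for $C_1$ large enough. Otherwise $n\ge12$, and we choose
$$
L=R+1,\qquad k=\Big\lfloor\frac n{4(R+2)}\Big\rfloor,\qquad h=3\sqrt{\log n},\qquad \nu=\max\Big(2,\frac L{t}\Big),
$$
where $t$ is defined by $16^{-t}=25\eps/4$. Then $4N\le n\le8(R+2)k$. Since $\eps\le1/100$, one has $t\ge\frac15\log(1/\eps)$. It follows that $\nu\le10\theta$ and
\begin{equation}\label{eq:kappa}
\kappa\le180\,\theta\sqrt{\log n}.
\end{equation}
As $(1-1/\nu)^\nu\ge1/4$ for $\nu\ge2$, we also have
\begin{equation}\label{eq:gap}
\frac{\omega_L^2}3\ge\frac{16^{-L/\nu}}3\ge\frac{16^{-t}}3>2\eps.
\end{equation}
A sample fails to be regular with probability at most $2Lk^2e^{-h^2/2}\le2n^{-5/2}\le1/24$.

Run the algorithm on ${\rm LP}(B)$. Let $Z=1$ if its output differs from $v_R$ by more than $\eps$, and $Z=0$ otherwise. In what follows, expectations also include the random seed.

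For a regular sample of $\bbP_R$, Lemma~\ref{lem:value} shows that the program belongs to $\Ll_n$ and has value $v_R$. Hence
$$
\bbE_RZ\le\frac13+\frac1{24}.
$$
For a regular sample of $\bbP_{R+1}$, the program belongs to $\Ll_n$ and has value $v_{R+1}$. This value differs from $v_R$ by more than $2\eps$, by Lemma~\ref{lem:value} and~\eqref{eq:gap}. A correct output therefore forces $Z=1$, and
$$
\bbE_{R+1}Z\ge\frac23-\frac1{24}.
$$

For each fixed seed, Lemma~\ref{lem:reduction} provides a deterministic algorithm of the kind studied in~\S\ref{sec:info}, and $Z$ is a function of $(\Pi_R,B_1,\dots,B_R,\Tt_R)$. Applying Proposition~\ref{prop:last} and averaging over the seed, we obtain $(R+1)\delta\ge1/4$. By~\eqref{eq:delta},
$$
n\le8(R+2)k\le32(R+1)(R+2)\,\kappa^2(2T+21+8\kappa^2).
$$
Together with~\eqref{eq:kappa}, this proves~\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:main}]
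Since $\theta\le2R$, Theorem~\ref{thm:main} gives
$$
n\le16\,C_1\big(R^4T\log n+R^6(\log n)^2\big).
$$
One of the two terms on the right is at least $n/2$, which implies (ii) and (iii). After discarding its empty rounds, the algorithm is also a $(T,T)$-algorithm. The same inequality with $R=T$ gives (i).

For (iv), we may assume that $T\le n^{1/3}$, and we again take $R=T$. Then $\theta\le2$, so that
$$
n\le16\,C_1T^2(T+\log n)\log n.
$$
Hence $T$ is at least a constant times $\min\big((n/\log n)^{1/3},\sqrt n/\log n\big)$. The second quantity is at least a constant times the first, and (iv) follows.
\end{proof}

\begin{rem}[scope of the result]
Problem~\eqref{eq:LCP} is a monotone linear complementarity problem, and~\eqref{eq:LP} is a convex quadratic program. The lower bounds therefore extend to these larger classes in the same model. They are bounds on information, proved on instances with real entries and dense blocks. They do not restrict algorithms that read the entries of $A$ directly, and they do not cover systems with zero or infinite diagonal weights.
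\end{rem}

\end{document}
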